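\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}
\newtheorem*{ques}{Question}
\newenvironment{prf}{\par\noindent Proof:}{\hfill$\Box$\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\wt}{\widetilde}
\newcommand{\db}{\bar\partial}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Transcendental $L^2$-Dolbeault numbers]{A negative answer to the holomorphic form of Atiyah's question: transcendental $L^2$-Dolbeault numbers on nilpotent covering spaces}
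\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an ample line bundle on a smooth projective surface whose $L^2$ holomorphic sections on the universal covering space form a module of von Neumann dimension $\pi$. The fundamental group is torsion free and two-step nilpotent, so it satisfies the strong Atiyah conjecture for $L^2$-Betti numbers. More generally, every real period is an integral linear combination of $L^2$-Dolbeault numbers of line bundles on projective manifolds with such fundamental groups.

\noindent 2020 AMS Classification: 32J27, 32L10, 14F35, 14K05, 46L10, 58J22.

\noindent Keywords: Coherent $L^2$-cohomology, Atiyah conjecture, von Neumann dimension, Nilpotent K\"ahler groups, Abelian varieties, Harmonic spinors, Periods.
\end{abstract}

\maketitle

This article is about the numbers which occur as von Neumann dimensions in complex algebraic geometry.

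Atiyah \cite{Ati} measured the $L^2$ kernel of an elliptic operator on a Galois covering space of a compact manifold by a real number, proved that the resulting index is an integer, and asked whether $L^2$-Betti numbers can be irrational. Austin \cite{Aus} showed that they can. Grabowski \cite{Gra} and Pichot, Schick and \.Zuk \cite{PSZ} obtained transcendental values on universal covering spaces. These three papers use groups of lamplighter type, with finite subgroups of unbounded order. For a torsion free elementary amenable group, on the other hand, all $L^2$-Betti numbers are integers by a theorem of Linnell \cite{Lin}.

In complex geometry the operator of interest is $\db$. Its $L^2$ kernel is central in the works of Gromov \cite{Gro} and Koll\'ar \cite{Kol}, and was made part of a cohomology theory for coherent sheaves by Campana and Demailly \cite{CD} and by Eyssidieux \cite{Eys1}.

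\vskip 0.3cm

Let $X$ be a complex projective manifold, $\wt X\to X$ a Galois covering space with group $\Gamma$, and $M$ a holomorphic vector bundle on $X$. Denote by $h^q_{(2)}(\wt X,M)$ the $\Gamma$-dimension of the space of $L^2$ harmonic $(0,q)$-forms on $\wt X$ with values in the pull-back of $M$. For $q=0$ this is the space of $L^2$ holomorphic sections. Atiyah's question has the following holomorphic form.

\begin{ques}
Is $h^q_{(2)}(\wt X,M)$ rational? Is it an integer when $\Gamma$ is torsion free?
\end{ques}

There are two classical ways to compute these numbers. One combines a vanishing theorem with the index theorem. The other is Fourier analysis, when $\Gamma$ is free abelian. Both give integers. The Dolbeault complex is not given by matrices over the group ring, so the topological results above do not decide the question, and we know of no earlier irrational example on a projective manifold. We show that both parts have a negative answer, for groups to which Linnell's theorem applies.

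\begin{theoi}\label{thm1}
There is a smooth projective surface $X$, with torsion free two-step nilpotent fundamental group $\Gamma$, and an ample line bundle $M$ on $X$ such that, on the universal covering space,
$$h^0_{(2)}(\wt X,M)=\pi.$$
There is another such pair with $h^0_{(2)}(\wt X,M)=\sqrt2$, for which $\Gamma$ is a lattice in the real Heisenberg group of dimension $13$.

In both cases, for every decreasing sequence of finite index subgroups $\Gamma_n\subset\Gamma$ with trivial intersection,
$$\lim_{n\to\infty}\frac{h^0(\Gamma_n\backslash\wt X,M)}{[\Gamma:\Gamma_n]}=h^0_{(2)}(\wt X,M).$$
\end{theoi}

The phenomenon persists for operators which involve no auxiliary bundle.

\begin{coroi}\label{cor2}
Among projective manifolds with torsion free two-step nilpotent fundamental group there are:
\begin{enumerate}
\item a threefold such that the $L^2$ holomorphic vector fields on its universal covering space have von Neumann dimension $\pi$;
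\item a spin surface such that, for every K\"ahler metric on it, the $L^2$ harmonic spinors on its universal covering space have transcendental von Neumann dimension.
\end{enumerate}
\end{coroi}

A real period in the sense of Kontsevich and Zagier \cite{KZ} is an absolutely convergent integral of a rational function over a semialgebraic subset of $\R^k$, both defined over $\Q$. Real algebraic numbers, $\log 2$ and $\zeta(3)$ are examples.

\begin{theoi}\label{thm3}
Every real period is an integral linear combination of numbers $h^q_{(2)}(\wt X,M)$, where $X$ is a projective manifold with torsion free two-step nilpotent fundamental group, $\wt X$ is its universal covering space and $M$ is a line bundle.
\end{theoi}

All these statements come from one formula. For a real symmetric matrix $S$, let $\ind S$ be the number of its negative eigenvalues.

\begin{theoi}\label{thm4}
Let $H(x)=H_0+x_1H_1+\dots+x_kH_k$, where $k\ge1$ and the $H_j$ are symmetric integral matrices of size $m\ge2$. Fix integers $c\ge1$, $\nu\ge4c$ and $1\le d\le m$, and set
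$$w_c(x)=\prod_{j=1}^k(c^2-x_j^2)^{3^{j-1}m}.$$
There is a projective manifold $X$ of dimension $d$, a line bundle $M$ on $X$, and a Galois covering space $\wt X\to X$ with torsion free two-step nilpotent group $\Gamma$, such that for $0\le q<d$:
$$h^q_{(2)}(\wt X,M)=\frac1{\nu^{k}}\int_{\{x\in[-c,c]^k\,:\,\ind H(x)=q\}}|\det H(x)|\,w_c(x)\,dx.$$
The covering is universal if $d\ge2$, and $M$ is ample if $H_0$ is positive definite.
\end{theoi}

The manifold $X$ lies in an abelian variety $A$, and certain line bundles $\beta_1,\dots,\beta_k$ on $A$ become trivial on $X$. This produces central elements in $\pi_1(X)$. We obtain $X$ by iterating Campana's construction of nilpotent K\"ahler groups \cite{Cam}, see also \cite{CT}. The new step is to take logarithms of the central elements in the von Neumann algebra of $\Gamma$. They allow us to extend the flat bundle with fibre $\ell^2\Gamma$ from $X$ to a holomorphic bundle on $A$. The extension is not flat: it is a direct integral of the real powers $\beta_1^{t_1}\otimes\dots\otimes\beta_k^{t_k}$. Its cohomology can be computed exactly, and restriction to $X$ preserves it in degrees less than $d$.

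Real powers of a line bundle on a covering space were used by Gromov \cite{Gro}. The integrand in Theorem \ref{thm4} is a cohomological rank function in the sense of Jiang and Pareschi \cite{JP}, taken along indefinite classes. The roundness of the ample cone of a product of elliptic curves is a known source of irrational and transcendental volumes of line bundles, due to Cutkosky \cite{Cut} and to K\"uronya, Lozovanu and Maclean \cite{KLM}. A volume is a limit over the powers of a line bundle, whereas here the line bundle is fixed.

\vskip 0.2cm

Section 1 collects three lemmas on holomorphic Hilbert bundles. Section 2 constructs the extension and computes its cohomology. Section 3 constructs $X$. Section 4 proves Theorem \ref{thm4} and treats finite coverings. Section 5 proves Theorem \ref{thm1} and Corollary \ref{cor2}, and Section 6 proves Theorem \ref{thm3}. We end with some remarks on the limits of the method.

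\section{Holomorphic Hilbert bundles}

\subsection{Dolbeault cohomology}

Let $Y$ be a compact hermitian manifold. A {\em Hilbert bundle} $\F$ on $Y$ is a locally trivial bundle whose fibre is a separable Hilbert space $\K$ and whose transition functions are holomorphic maps to $GL(\K)$ for the norm topology. We identify it with its sheaf of holomorphic sections and give it a smooth hermitian metric.

Two standard facts hold for $\K$-valued forms with their usual proofs, which rest on the formulas of Cauchy and Plancherel. First, the Dolbeault lemma holds. So $H^q(Y,\F)$ is the cohomology of the Fr\'echet complex $\mathcal A^{\bullet}(Y,\F)$ of smooth $(0,\bullet)$-forms, and we give it the quotient topology. Second, elliptic regularity holds for the Laplacian $\Delta=\db\db^*+\db^*\db$, whose principal symbol is scalar. So $\Delta$ is essentially self-adjoint and $\mathcal A^{\bullet}(Y,\F)=\bigcap_n\mathrm{Dom}(\Delta^n)$ as Fr\'echet spaces. Let $\HH^q(Y,\F)$ be the Hilbert space of harmonic forms of degree $q$.

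\begin{lem}\label{hodge}
The Hausdorff quotient of $H^q(Y,\F)$ is topologically isomorphic to $\HH^q(Y,\F)$. If $\Delta$ is bounded below by a positive constant in degree $q$, then $H^q(Y,\F)=0$.
\end{lem}
\begin{prf}
We use the spectral homotopy of \cite[Section 5.1]{Eys2}, see also \cite{BL}. For $\epsilon\ge0$ let $\Pi_\epsilon$ be the spectral projector of $\Delta$ on $[0,\epsilon]$. For $\epsilon>0$ let $G_\epsilon=\Delta^{-1}(1-\Pi_\epsilon)$. These operators act continuously on smooth forms and commute with $\db$. If $u$ is smooth and closed, then
$$u-\Pi_\epsilon u=\db\,\db^*G_\epsilon u.$$
This gives the second assertion. As $\epsilon\to0$, $\Pi_\epsilon u$ tends to $\Pi_0u$ in the Fr\'echet topology. Hence the kernel of $\Pi_0$ on closed forms is the closure of the exact forms. The inclusion of $\HH^q$ is a continuous section of $\Pi_0$, which gives the first assertion.
\end{prf}

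\subsection{Von Neumann dimensions}

Let $\Gamma$ be a countable group. Call $\F$ a {\em $\Gamma$-bundle} if its fibre is $\C^r\otimes\ell^2\Gamma$ and its transition functions and metric commute with the right regular representation. A measurable unitary trivialization then identifies the $L^2$ forms of degree $q$, equivariantly, with $\mathfrak H\hat\otimes\ell^2\Gamma$ for some Hilbert space $\mathfrak H$. If $(e_i)$ is an orthonormal basis of $\mathfrak H$ and $\delta\in\ell^2\Gamma$ is the Dirac mass at $1$, then
\begin{equation}\label{trace}
\dim_\Gamma\HH^q(Y,\F)=\sum_i\langle\Pi_0(e_i\otimes\delta),e_i\otimes\delta\rangle.
\end{equation}
This number is invariant under bounded equivariant isomorphisms \cite[Chapter 1]{Luc}.

Suppose $\wt X\to X$ is a Galois covering with group $\Gamma$, and $\F$ is the tensor product of $M$ with the flat unitary bundle attached to the left regular representation. Then $\F$ is the $L^2$ direct image sheaf of \cite{CD,Eys1}, and $\dim_\Gamma\HH^q(X,\F)=h^q_{(2)}(\wt X,M)$.

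\begin{lem}\label{samedim}
Let $\F$, $\F'$ be $\Gamma$-bundles on $Y$, $Y'$. If a continuous equivariant morphism of complexes $\phi:\mathcal A^\bullet(Y,\F)\to\mathcal A^\bullet(Y',\F')$ is bijective on $H^q$, then $\dim_\Gamma\HH^q(Y,\F)=\dim_\Gamma\HH^q(Y',\F')$.
\end{lem}
\begin{prf}
We argue as in \cite[3.9]{CD}. Let $Z^q$, $Z'^q$ be the spaces of closed forms. The map $(\phi,\db):Z^q\oplus\mathcal A^{q-1}(Y',\F')\to Z'^q$ is a continuous surjection of Fr\'echet spaces, hence is open. So the bijection on $H^q$ is a homeomorphism. Pass to Hausdorff quotients and apply Lemma \ref{hodge}.
\end{prf}

\subsection{Restriction to a submanifold}

\begin{lem}\label{restrict}
Let $X\subset Y$ be a closed submanifold and $K_\bullet\to\OO_X$ a finite resolution by vector bundles on $Y$, with $K_0=\OO_Y$. Let $\F$ be a Hilbert bundle such that $H^i(Y,K_\ell\otimes\F)=0$ for all $\ell\ge1$ and $i<\ell+d$. Then the restriction map $H^q(Y,\F)\to H^q(X,\F|_X)$ is bijective for $q<d$.
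\end{lem}
\begin{prf}
Away from $X$ the complex $K_\bullet$ is locally split exact. Near a point of $X$ it is homotopy equivalent to the Koszul complex of coordinates $z_1,\dots,z_r$ defining $X$. By power series expansion, the Koszul complex of $\K$-valued holomorphic functions resolves the $\K$-valued holomorphic functions on $X$. Hence $K_\bullet\otimes\F$ resolves $\F|_X$.

The kernel $\mathcal I$ of $\F\to\F|_X$ is thus resolved by the $K_\ell\otimes\F$, $\ell\ge1$. The groups $H^{i+\ell-1}(Y,K_\ell\otimes\F)$ vanish for $i\le d$, so $H^i(Y,\mathcal I)=0$ for $i\le d$. The long exact sequence concludes the proof.
\end{prf}

\section{Real powers of line bundles on an abelian variety}

\subsection{Notations}

Let $E=\C/\Z[i]$, $A=E^g$ and $V=\C^g$. We use Lebesgue measure on $V$, so that $A$ has volume $1$, and we declare the $d\bar z_a$ orthonormal. A hermitian line bundle has {\em matrix} $S$, a real symmetric matrix of size $g$, if its Chern form is $\frac i2\sum S_{ab}\,dz_a\wedge d\bar z_b$. Equivalently, it has local holomorphic frames of squared norm $\exp(-\pi\sum S_{ab}z_a\bar z_b)$.

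Every integral symmetric matrix is the matrix of a line bundle on $A$. Indeed it is an integral combination of matrices $vv^T$ with $v\in\Z^g$, and $vv^T$ is obtained by pulling back a line bundle of degree one under $z\mapsto\sum v_az_a$.

Fix line bundles $\beta_1,\dots,\beta_k$ on $A$ with matrices $B_1,\dots,B_k$. Let $P\to A$ be the principal $(\C^*)^k$-bundle of $k$-tuples of nonzero vectors in $\beta_1^{-1},\dots,\beta_k^{-1}$. It is aspherical, and $\Gamma=\pi_1(P)$ is a central extension
$$0\to Z=\Z^k\to\Gamma\to\Z^{2g}\to0$$
whose commutator pairing is given, up to sign, by the classes $c_1(\beta_j)$. In particular $\Gamma$ is torsion free and nilpotent of class at most two.

We set $Q=[-\frac12,\frac12]^k$. For a symmetric matrix $S$ and $t\in Q$ we write
$$S(t)=S+t_1B_1+\dots+t_kB_k.$$

\subsection{The Hilbert bundle attached to a unitary representation}

The group $\C^k$ acts on $P$ through $w\mapsto(e^{2\pi iw_j})_j$. This action lifts to the universal covering space $\wt P$ and commutes with $\Gamma$. The subgroup $\Z^k\subset\C^k$ acts as $Z\subset\Gamma$. Hence $\wt P/\C^k=V$, and $\wt P\to A$ is a holomorphic principal bundle under the complex Lie group
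$$G=(\Gamma\times\C^k)/\{(z,-z):z\in Z\}.$$

Let $\rho$ be a unitary representation of $\Gamma$ on a separable Hilbert space $\K$, and let $\zeta_1,\dots,\zeta_k$ be the standard basis of $Z$. Define $T_j$ by applying to $\rho(\zeta_j)$ the Borel function $e^{2\pi it}\mapsto t\in(-\frac12,\frac12]$. The $T_j$ are bounded and self-adjoint. They commute with each other, with $\rho(\Gamma)$, and with the commutant of $\rho(\Gamma)$. The formula
$$\rho(\gamma,w)=\rho(\gamma)\exp\Big(2\pi i\sum_jw_jT_j\Big)$$
extends $\rho$ to a holomorphic representation $G\to GL(\K)$. Let $\W_\rho$ be the associated Hilbert bundle on $A$. Its sections are the $G$-equivariant maps $u:\wt P\to\K$.

\begin{lem}\label{flat}
Let $X\subset A$ be a submanifold with a holomorphic section $\sigma:X\to P$. Then $\W_\rho|_X$ is the flat bundle attached to $\rho$ and to the $\Gamma$-covering $\wt X=X\times_P\wt P$ of $X$. The identification is holomorphic and commutes with the commutant of $\rho(\Gamma)$.
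\end{lem}
\begin{prf}
The inclusion $\wt X\subset\wt P|_X$ is a holomorphic reduction of the structure group from $G$ to $\Gamma$.
\end{prf}

Let $r_j:\wt P\to\R_{>0}$ be the norm of the $j$-th vector and set $r^{-T}=\exp(-\sum T_j\log r_j)$. An element $w\in\C^k$ multiplies $r_j$ by $|e^{2\pi iw_j}|$. So $\|r^{-T}u\|$ is $G$-invariant for every section $u$, and defines a hermitian metric on $\W_\rho$. In the trivialization given by a local holomorphic section $\xi$ of $\wt P$ it reads
$$\langle e^{-\sum\varphi_jT_j}u,u\rangle,\qquad\varphi_j=\log r_j(\xi)^2,$$
and $e^{-\varphi_j}$ is the squared norm of a holomorphic frame of $\beta_j$.

We say that $\rho$ has {\em weight} $t$ if $T_j=t_j\mathrm{Id}$ for all $j$. In this case, if $L$ is a line bundle with matrix $S$, then $L\otimes\W_\rho$ is locally the tensor product of $\K$ with a hermitian line bundle with matrix $S(t)$.

\subsection{A vanishing theorem}

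Let $L$ have matrix $S$ and let $\rho$ have weight $t$. Choose orthonormal coordinates on $V$ in which $S(t)$ is diagonal, with entries $\lambda_1,\dots,\lambda_g$. Let $\nabla_a$, $\nabla_{\bar a}$ be the covariant derivatives of $L\otimes\W_\rho$ along $\partial/\partial z_a$, $\partial/\partial\bar z_a$. They commute, except that $[\nabla_a,\nabla_{\bar a}]=\pi\lambda_a$. The formal adjoint of $\nabla_{\bar a}$ is $-\nabla_a$. Expanding $\Delta$ and integrating by parts, we get for a smooth form $u=\sum_Ju_J\,d\bar z_J$:
\begin{align}
\langle\Delta u,u\rangle&=\sum_J\Big(\sum_{a\notin J}\|\nabla_{\bar a}u_J\|^2+\sum_{a\in J}\|\nabla_au_J\|^2\Big),\label{bk1}\\
\|\nabla_au_J\|^2&=\|\nabla_{\bar a}u_J\|^2+\pi\lambda_a\|u_J\|^2.\label{bk2}
\end{align}

\begin{prop}\label{vanish}
Let $L$ have matrix $S$. Assume that for every $t\in Q$ the matrix $S(t)$ has at least $n$ eigenvalues $\le-1$. Then $H^q(A,L\otimes\W_\rho)=0$ for every unitary representation $\rho$ and every $q<n$.
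\end{prop}
\begin{prf}
Assume first that $\rho$ has a weight. If $|J|=q<n$, there is $a\notin J$ with $\lambda_a\le-1$. Then $\|\nabla_{\bar a}u_J\|^2\ge\pi\|u_J\|^2$ by (\ref{bk2}). So $\Delta\ge\pi$ in degree $q$ by (\ref{bk1}).

In general, the spectral theorem for $(T_1,\dots,T_k)$ writes $\rho$ as a direct integral of representations having a weight. The space of $L^2$ forms and the operator $\Delta$ decompose accordingly. Hence $\Delta\ge\pi$ in degree $q$, and Lemma \ref{hodge} applies.
\end{prf}

\subsection{The regular representation}

Let $\reg$ be the left regular representation of $\Gamma$. The $T_j$ commute with right translations, so $\W_\reg$ is a $\Gamma$-bundle.

\begin{prop}\label{formula}
If $L$ has matrix $S$, then for every $q$:
$$\dim_\Gamma\HH^q(A,L\otimes\W_\reg)=\int_{\{t\in Q\,:\,\ind S(t)=q\}}|\det S(t)|\,dt.$$
\end{prop}
\begin{prf}
The Fourier transform along $Z$ gives $\ell^2\Gamma=\int_Q^\oplus\K_t\,dt$. Here $\K_t$ is the space of functions $\phi$ on $\Gamma$ such that $\phi(z^{-1}\gamma)=e^{2\pi i\langle t,z\rangle}\phi(\gamma)$ for $z\in Z$, with $|\phi|$ square summable on $\Gamma/Z$. For $t$ in the interior of $Q$ it is a representation of weight $t$, whose bundle we denote by $\W_t$. The component $\delta_t$ of $\delta$ is a unit vector supported on $Z$.

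To a section $u$ of $\W_t$ attach the function $\xi\mapsto u(\xi)(1)$ on $\wt P$. It is a section of the hermitian line bundle $\beta^t$ on $V=\wt P/\C^k$ defined by the character $w\mapsto e^{2\pi i\langle t,w\rangle}$. Since $u(\xi)(\gamma)=u(\gamma^{-1}\xi)(1)$, this identifies the $L^2$ forms on $A$ with values in $L\otimes\W_t$ with the $L^2$ forms on $V$ with values in $L\otimes\beta^t$. The identification is unitary and respects $\db$.

Let $F\subset V$ be the unit cube. Choose a section $\xi$ of $\wt P$ over $F$ and use the unitary trivialization $u\mapsto(r^{-T}u)\circ\xi$ in (\ref{trace}). The vectors $e_i\otimes\delta_t$ correspond to an orthonormal basis of the forms on $V$ supported in $F$. If $\Pi^t$ denotes the harmonic projector of $L\otimes\beta^t$ on $V$ in degree $q$, we get
$$\dim_\Gamma\HH^q(A,L\otimes\W_\reg)=\int_Q\sum_i\langle\Pi^t(e_i\otimes\delta_t),e_i\otimes\delta_t\rangle\,dt=\int_Q\int_F\operatorname{tr}\Pi^t(v,v)\,dv\,dt.$$

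It remains to compute $\Pi^t$, which is classical. The bundle $L\otimes\beta^t$ has matrix $S(t)$. In the coordinates used for (\ref{bk1}) it is isomorphic to the trivial bundle with metric $\exp(-\pi\sum\lambda_a|z_a|^2)$. By (\ref{bk1}), an $L^2$ form is harmonic if and only if
$$u_J=f_J\exp\Big(\pi\sum_{a\in J}\lambda_a|z_a|^2\Big)$$
for all $J$, with $f_J$ antiholomorphic in $z_a$ for $a\in J$ and holomorphic in the other variables. Then
$$\|u_J\|^2=\int_V|f_J|^2\exp\Big(\pi\sum_{a\in J}\lambda_a|z_a|^2-\pi\sum_{a\notin J}\lambda_a|z_a|^2\Big).$$
If this is finite and nonzero, then $\lambda_a<0$ for $a\in J$ and $\lambda_a>0$ for $a\notin J$. So $\Pi^t=0$ unless $S(t)$ is invertible of index $q$. In that case the harmonic space is a tensor product of Fock spaces with weights $e^{-\pi|\lambda_a||z_a|^2}$. Their Bergman densities are the constants $|\lambda_a|$. Hence $\operatorname{tr}\Pi^t(v,v)=|\det S(t)|$.
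\end{prf}

\section{Projective manifolds with nilpotent fundamental group}

In this section $H$, $c$, $\nu$ and $d$ are as in Theorem \ref{thm4}.

\subsection{The line bundles}\label{data}

Set $A_0=E^m$ and $A_j=A_{j-1}\times E^{g_j}\times E^{g_j}$, where $g_j=\dim A_{j-1}=3^{j-1}m$. Set $A=A_k$ and $n_j=2g_j$, so that
$$\dim A_j=m+n_1+\dots+n_j.$$
We pull back line bundles from factors of $A$ without change of notation, and extend their matrices by zeros. On $A_j$, respectively on $A$, consider the matrices
$$B_j=\nu H_j\oplus\nu I_{g_j}\oplus(-\nu I_{g_j}),\qquad S=H_0\oplus cI.$$
With $x=\nu t$ we have
\begin{equation}\label{St}
S(t)=H(x)\oplus\bigoplus_{j=1}^k\Big((c+x_j)I_{g_j}\oplus(c-x_j)I_{g_j}\Big).
\end{equation}
Let $M$ be a line bundle with matrix $S$. Choose a multiple $R$ of $\nu$ such that
$$R\ge1+\nu\max_j\|H_j\|+\max_{t\in Q}\|S(t)\|.$$
Choose line bundles $L_j$, $L_j'$ on $A_j$ and $\Theta$ on $A$ with respective matrices
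$$(RI+\nu H_j)\oplus\nu I\oplus0,\qquad RI\oplus0\oplus\nu I,\qquad RI.$$
We take them to be $\nu$-th powers of ample line bundles, respectively on the product of the first two factors of $A_j$, on the product of its first and third factors, and on $A$. Since $\nu\ge3$ they are very ample there.

These two products have dimension $n_j$. So $n_j+1$ general sections $s_0,\dots,s_{n_j}$ of $L_j$, and $s'_0,\dots,s'_{n_j}$ of $L'_j$, define morphisms $f_j,f'_j:A_j\to\PP^{n_j}$, and $(f_j,f_j')$ is finite.

Put $\beta_j=L_j\otimes L_j'^{-1}$. Its matrix is $B_j$. Define $P$ and $\Gamma$ as in Section 2. Since $B_j\neq0$, the group $\Gamma$ is not abelian.

\subsection{Construction of $X$}

We use the Lefschetz theorem of Goresky and MacPherson \cite[Part II, Section 1.2]{GM}, combined with Bertini's theorem.

\begin{theo}\label{lefschetz}
Let $U$ be a smooth connected quasi-projective variety and $\Phi:U\to\PP^n$ a morphism with finite fibres. Let $\Lambda$ be a general linear subspace of codimension $e<\dim U$. Then the scheme $\Phi^{-1}(\Lambda)$ is smooth and connected of dimension $\dim U-e$. The map $\pi_1(\Phi^{-1}(\Lambda))\to\pi_1(U)$ is surjective, and it is bijective if $\dim U-e\ge2$.
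\end{theo}

\begin{prop}\label{construct}
After a general linear change of the sections defining each $f_j$, and for general $D_1,\dots,D_{m-d}\in|\Theta|$, the scheme
$$X=\{a\in A: f_j(a)=f'_j(a)\text{ for all }j\}\cap D_1\cap\dots\cap D_{m-d}$$
is smooth and connected of dimension $d$. There is a holomorphic section $\sigma:X\to P$ such that $\sigma_*:\pi_1(X)\to\Gamma$ is surjective, and bijective if $d\ge2$.
\end{prop}
\begin{prf}
Let $P_j\to A_j$ be the torus bundle defined by $\beta_1,\dots,\beta_j$. We construct inductively connected submanifolds $X_j\subset A_j$ of dimension $m$, with sections $\sigma_j:X_j\to P_j$ inducing isomorphisms of fundamental groups. Start with $X_0=P_0=A_0$.

Let $Y=X_{j-1}\times E^{g_j}\times E^{g_j}$. Let $U$ be the variety of pairs $(y,\phi)$, where $y\in Y$ and $\phi:L_{j,y}\to L'_{j,y}$ is an isomorphism, that is, a nonzero vector of $\beta_j^{-1}$. Then $\dim U=m+n_j+1$. The $\C^*$-bundle $U\to Y$ is the pull-back under $\sigma_{j-1}\times\mathrm{id}$ of the $\C^*$-bundle
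$$P_j\to P_{j-1}\times E^{g_j}\times E^{g_j}.$$
The base of the latter is aspherical, so $\pi_1(\C^*)$ injects in $\pi_1(P_j)$, hence also in $\pi_1(U)$. Comparing the two homotopy sequences gives $\pi_1(U)\cong\pi_1(P_j)$.

Following \cite{Cam}, consider
$$\Phi:U\to\PP^{2n_j+1},\qquad(y,\phi)\mapsto[\phi s_0(y):\dots:\phi s_{n_j}(y):s'_0(y):\dots:s'_{n_j}(y)].$$
The point $\Phi(y,\phi)$ determines $(f_j(y),f_j'(y))$, and together with $y$ it determines $\phi$. So $\Phi$ has finite fibres. A general linear subspace $\Lambda$ of codimension $n_j+1$ is the graph of an invertible matrix. After changing the $s_i$ by this matrix, $\Phi^{-1}(\Lambda)$ is defined by the equations $\phi s_i(y)=s'_i(y)$. Where $s_i\neq0$, the $i$-th equation determines $\phi$ and the others say that $f_j(y)=f'_j(y)$. So $\Phi^{-1}(\Lambda)$ projects isomorphically onto the subscheme $X_j=\{f_j=f'_j\}$ of $Y$. The inverse map gives $\sigma_j$. Since $m\ge2$, Theorem \ref{lefschetz} completes the induction.

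Finally apply Theorem \ref{lefschetz} to the embedding of $X_k$ given by $\Theta$.
\end{prf}

\subsection{A resolution of $\OO_X$}

\begin{lem}\label{resolution}
There is a finite resolution $K_\bullet\to\OO_X$ on $A$, with $K_0=\OO_A$, such that each $K_\ell$ is a direct sum of line bundles with the following property. If $C$ is the matrix of a summand of $K_\ell$, $\ell\ge1$, then for every $t\in Q$ the matrix $S(t)+C$ has at least $\ell+d$ eigenvalues $\le-1$.
\end{lem}
\begin{prf}
The diagonal of $\PP^n\times\PP^n$ has codimension $n$ and is defined by the maximal minors of $\OO^{n+1}\to\OO(1,0)\oplus\OO(0,1)$. It is therefore resolved by the Eagon--Northcott complex \cite[Theorem A2.10]{Eis}. The term of degree $0$ is $\OO$. For $1\le\ell\le n$, the term of degree $\ell$ is a sum of line bundles $\OO(-a,-b)$ with $a,b\ge1$ and $a+b=\ell+1$.

Let $K_\bullet$ be the tensor product of the pull-backs of these complexes by the $(f_j,f'_j)$ and of the Koszul complex of $D_1,\dots,D_{m-d}$. Locally it is homotopy equivalent to the Koszul complex on $n_1+\dots+n_k+m-d$ equations of $X$. This number is the codimension of $X$, so $K_\bullet$ resolves $\OO_X$. A summand of $K_\ell$ has the form
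$$\Theta^{-a}\otimes\bigotimes_{j\in J}\big(L_j^{-a_j}\otimes L_j'^{-b_j}\big),$$
where $J\subset\{1,\dots,k\}$, $a_j,b_j\ge1$, $0\le a\le m-d$ and $\ell\le a+\sum_{j\in J}n_j$. The matrices of $\Theta$, $L_j$ and $L'_j$ are all semipositive.

If $a\ge1$, then $S(t)+C\le S(t)-RI\le-I$, and $\dim A\ge\ell+d$.

If $a=0$, then $J$ is not empty. Let $j=\max J$. On the tangent space of $A_j$ we have
$$C\le-\big((2RI+\nu H_j)\oplus\nu I\oplus\nu I\big).$$
Moreover $c\pm x_j-\nu\le c-\nu/2\le-1$. By (\ref{St}) and the choice of $R$, we get $S(t)+C\le-I$ on this subspace. Its dimension is $m+n_1+\dots+n_j\ge d+\ell$, and the min-max principle applies.
\end{prf}

\section{Proof of Theorem \ref{thm4}}

\subsection{The infinite covering}

Let $X$ be given by Proposition \ref{construct} and let $\wt X=X\times_P\wt P$. This is a connected Galois covering with group $\Gamma$, universal if $d\ge2$. If $H_0$ is positive definite, so is $S$, and $M$ is ample.

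\begin{prop}\label{iso}
For every unitary representation $\rho$ of $\Gamma$ and every $q<d$, the restriction map $H^q(A,M\otimes\W_\rho)\to H^q(X,M\otimes\W_\rho|_X)$ is bijective.
\end{prop}
\begin{prf}
By Lemma \ref{resolution} and Proposition \ref{vanish}, $H^i(A,K_\ell\otimes M\otimes\W_\rho)=0$ for $\ell\ge1$ and $i<\ell+d$. Apply Lemma \ref{restrict}.
\end{prf}

Take $\rho=\reg$. Restriction of smooth forms is continuous and equivariant. The Fr\'echet topology on smooth forms does not depend on the metric, so we may use on $X$ the flat metric provided by Lemma \ref{flat}. Lemma \ref{samedim} and Proposition \ref{formula} give, for $q<d$:
\begin{equation}\label{main}
h^q_{(2)}(\wt X,M)=\int_{\{t\in Q\,:\,\ind S(t)=q\}}|\det S(t)|\,dt.
\end{equation}
Now use (\ref{St}). If $|x_j|>c$ for some $j$, then $\ind S(t)\ge g_j\ge m>q$. If $x\in[-c,c]^k$, then $t\in Q$, $\ind S(t)=\ind H(x)$ and $|\det S(t)|=|\det H(x)|\,w_c(x)$. Since $dt=\nu^{-k}dx$, Theorem \ref{thm4} is proved.

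\subsection{Finite coverings}

\begin{prop}\label{tower}
Assume that $\det H$ is not identically zero. Let $(\Gamma_n)$ be a decreasing sequence of finite index subgroups of $\Gamma$ with trivial intersection, and let $X_n=\Gamma_n\backslash\wt X$. For $q<d$, the ratio $h^q(X_n,M)/[\Gamma:\Gamma_n]$ tends to $h^q_{(2)}(\wt X,M)$.
\end{prop}
\begin{prf}
Let $\rho_n$ be the permutation representation on $\Gamma/\Gamma_n$. By Lemma \ref{flat}, $\W_{\rho_n}|_X$ is the direct image of $\OO_{X_n}$. So $h^q(X_n,M)=h^q(A,M\otimes\W_{\rho_n})$ by Proposition \ref{iso}.

Let $Q_n\subset(-\frac12,\frac12]^k$ be the finite set of characters of $Z$ trivial on $Z\cap\Gamma_n$. Since $Z$ is central, $Z/(Z\cap\Gamma_n)$ acts freely on $\Gamma/\Gamma_n$. Hence $\rho_n=\bigoplus_{t\in Q_n}\rho_{n,t}$, where $\rho_{n,t}$ has weight $t$ and dimension $e_n=[\Gamma:\Gamma_n]/|Q_n|$.

Suppose $S(t)$ is invertible. By (\ref{bk1}) and (\ref{bk2}), the cohomology of $M\otimes\W_{\rho_{n,t}}$ is concentrated in degree $\ind S(t)$. By Riemann--Roch its dimension is $e_n|\det S(t)|$.

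For arbitrary $t$, the dimension is at most $Ce_n$ with $C$ independent of $n$ and $t$. Indeed the curvature is uniformly bounded. The Bochner formula and the mean value inequality then give $\sup|u|^2\le C'\|u\|^2$ for harmonic forms, with $C'$ uniform. So the kernel of the harmonic projector has norm at most $C'$ on the diagonal, and we integrate its trace.

The Fourier transform of the uniform probability measure on $Q_n\subset\R^k/\Z^k$ is the characteristic function of $Z\cap\Gamma_n$. These measures therefore converge weakly to Lebesgue measure. The set $\{\det S(t)=0\}\cup\partial Q$ is closed and negligible, and the integrand of (\ref{main}), extended by zero, is bounded and continuous outside it. The result follows.
\end{prf}

\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor2}}

\subsection{Two pencils of $2\times2$ matrices}\label{pencils}

Take $m=d=2$, $k=2$, $c=1$ and
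$$H(x,y)=\begin{pmatrix}1+x&y\\y&1-x\end{pmatrix}.$$
The eigenvalues are $1\pm\sqrt{x^2+y^2}$. The index is $0$ on the closed unit disc $\mathbb D$ and $1$ outside. Theorem \ref{thm4} gives
$$h^0_{(2)}(\wt X,M)=\frac1{\nu^2}\int_{\mathbb D}(1-x^2-y^2)(1-x^2)^2(1-y^2)^6\,dx\,dy.$$
The integral of a monomial over $\mathbb D$ lies in $\Q\pi$, and the integrand is positive in the interior. So the integral is a positive rational multiple of $\pi$.

Next take $m=d=2$, $k=1$, $c=2$ and $H(x)=\left(\begin{smallmatrix}1&x\\x&2\end{smallmatrix}\right)$. Then
$$h^0_{(2)}(\wt X,M)=\frac1\nu\int_{-\sqrt2}^{\sqrt2}(2-x^2)(4-x^2)^2\,dx=\frac{736\sqrt2}{21\,\nu}.$$
Here $A=E^6$ and $B_1$ is invertible. So $\Gamma$ is a central extension of $\Z^{12}$ by $\Z$ with nondegenerate commutator pairing, that is, a lattice in the Heisenberg group of dimension $13$.

In both cases $M$ is ample and $h^0_{(2)}(\wt X,M)=\nu^{-k}\frac ab\alpha$, where $\alpha$ is $\pi$ or $\sqrt2$ and $a,b$ are positive integers independent of $\nu$. For $\nu=4ca$ this is $\alpha/e$ with $e$ a positive integer. Since $\Gamma$ maps onto $\Z$, it has a subgroup of index $e$. Replacing $X$ by the corresponding \'etale covering multiplies von Neumann dimensions by $e$. Together with Proposition \ref{tower}, this proves Theorem \ref{thm1}.

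\subsection{Vector fields}

We use the compatibility of $L^2$-cohomology with direct images, see \cite[3.3]{CD} and \cite[Section 6]{Eys1}. Let $f:Y\to X$ be a morphism of projective manifolds, $\wt Y=Y\times_X\wt X$, and $F$ a vector bundle on $Y$. Then $h^q_{(2)}(\wt Y,F)=h^q_{(2)}(\wt X,f_*F)$ for $q=0$, and for all $q$ if $f$ is finite.

Let $(X,M)$ be the first pair of Theorem \ref{thm1}. An $L^2$ holomorphic section of a bundle pulled back from $X$ tends to zero at infinity, by the mean value inequality. The maximum principle then shows that $\OO_X$ has no nonzero $L^2$ section on $\wt X$. The same holds for $T_X$, which is a subbundle of a trivial bundle since $X$ is immersed in $A$. It also holds for $M^{-1}$: multiply a power of the section by a nonzero section of a power of $M$ on $X$.

Let $f:Y=\PP(\OO_X\oplus M)\to X$. Then $\pi_1(Y)=\pi_1(X)$, and there is an exact sequence
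$$0\to M\oplus\OO_X\oplus M^{-1}\to f_*T_Y\to T_X\to0.$$
Hence $h^0_{(2)}(\wt Y,T_Y)=h^0_{(2)}(\wt X,M)=\pi$. This is the first part of Corollary \ref{cor2}.

\subsection{Harmonic spinors}

Let $X\subset A$ be the surface given by the first pencil of \ref{pencils} with $\nu=4$. By Theorem \ref{thm4},
$$h^0_{(2)}(\wt X,M)-h^1_{(2)}(\wt X,M)=\frac1{16}\int_{[-1,1]^2}(1-x^2-y^2)\,w_1(x,y)\,dx\,dy\in\Q.$$
So $h^1_{(2)}(\wt X,M)$ is transcendental.

The normal bundle of $X$ is $f_1^*T_{\PP^{n_1}}\oplus f_2^*T_{\PP^{n_2}}$, and $L_2\cong L_2'$ on $X$. Hence $N=K_X\otimes M^{-2}$ is the restriction of
$$L_1^{n_1+1}\otimes L_2^{n_2-1}\otimes(L_2\otimes L_2'\otimes M^{-2}).$$
The last factor has a positive definite matrix, by the choice of $R$ and because $\nu>2c$. So this bundle is ample on $A$, and $N^2$ is ample and globally generated.

Let $\tau$ be the tautological section on the total space of $N$. Together, $\tau^2$ and $H^0(X,N^2)$ define a morphism with finite fibres from this total space to a projective space. Its general hyperplane section is a double covering $f:Y=\{\tau^2=s\}\to X$. By Theorem \ref{lefschetz}, $Y$ is smooth and $\pi_1(Y)=\pi_1(X)$.

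We have $K_Y=f^*(K_X\otimes N)$ and $f_*\OO_Y=\OO_X\oplus N^{-1}$. Thus $\theta=f^*(K_X\otimes M^{-1})$ is a square root of $K_Y$, and
$$f_*\theta=(K_X\otimes M^{-1})\oplus M.$$
For any K\"ahler metric, the Dirac operator of the spin structure $\theta$ is $\sqrt2(\db+\db^*)$ on $\theta$-valued $(0,\bullet)$-forms \cite{Hit}. The Hodge star operator gives $h^q_{(2)}(\wt X,K_X\otimes M^{-1})=h^{2-q}_{(2)}(\wt X,M)$. The dimension of the space of $L^2$ harmonic spinors on $\wt Y$ is therefore
$$\sum_qh^q_{(2)}(\wt Y,\theta)=2\sum_qh^q_{(2)}(\wt X,M)=2\chi(X,M)+4h^1_{(2)}(\wt X,M),$$
the last equality being the $L^2$ index theorem \cite{Ati}. This number is transcendental, and Corollary \ref{cor2} is proved.

\section{Proof of Theorem \ref{thm3}}

Let $\mathcal V$ be the $\Q$-vector space spanned by the integrals
$$\int_{[-c,c]^k}|\det H(x)|\,w_c(x)\,dx,$$
where $H$ and $c$ are as in Theorem \ref{thm4} and $H$ has the constant $1\times1$ matrix $(1)$ as a direct summand. For such an $H$ the index is always less than $m$. Apply Theorem \ref{thm4} with $d=m$ and sum over $q<m$. This shows that $\nu^{-k}$ times the integral is a sum of $L^2$-Dolbeault numbers of the required kind, for every $\nu\ge4c$. So every element of $\mathcal V$ is an integral combination of such numbers. We must show that $\mathcal V$ contains all real periods.

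\subsection{Integrals of polynomials vanishing on the boundary}

The next lemma is a form of a result of Helton, McCullough and Vinnikov \cite{HMV}. We include a proof over $\Z$.

\begin{lem}\label{detrep}
For every $p\in\Z[x_1,\dots,x_k]$ there is a symmetric matrix $H(x)$, with integral affine entries, such that $\det H=\pm2p$.
\end{lem}
\begin{prf}
Let $\mu$ be the column of all monomials of degree at most $\deg p$, ordered by degree. Each nonconstant monomial is a variable times an earlier one. Hence $U\mu=v$, where $v=(1,0,\dots,0)^T$ and $U$ is unipotent triangular with integral affine entries. Write $p=u^T\mu=u^TU^{-1}v$ with $u$ integral, and set
$$H=\begin{pmatrix}0&u^T&v^T\\u&0&U^T\\v&U&0\end{pmatrix}.$$
The block $\left(\begin{smallmatrix}0&U^T\\U&0\end{smallmatrix}\right)$ has determinant $\pm1$, and its Schur complement is $-2u^TU^{-1}v$.
\end{prf}

\begin{lem}\label{boundary}
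Let $p_1,\dots,p_r,f\in\Q[x_1,\dots,x_k]$ and $p=p_1\cdots p_r$. If the set $\Omega=\{p_1>0,\dots,p_r>0\}$ is bounded, then $\int_\Omega pf\in\mathcal V$.
\end{lem}
\begin{prf}
The function $1_\Omega\,pf=2^{-r}f\prod_i(p_i+|p_i|)$ is a sum of terms $a|b|$ with $a,b\in\Q[x]$. Since
$$4a|b|=|(a+1)^2b|-|(a-1)^2b|,$$
Lemma \ref{detrep} writes it as a rational combination of finitely many functions $|\det H|$. After adding identity blocks, these matrices all have the same size and all have $(1)$ as a summand. They then share the same weight $w_c$. Hence $\int_\Omega pf\,w_c\in\mathcal V$ for every integer $c$ such that $\Omega\subset[-c,c]^k$.

This integral is a polynomial in $c$. By interpolation all its coefficients lie in $\mathcal V$. Since $w_c$ is monic in $c$, one of them is $\int_\Omega pf$.
\end{prf}

\subsection{Volumes}

We remove the factor $p$ by means of Bernstein's functional equation, which was applied to periods in \cite{BB}.

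\begin{lem}\label{volume}
With $\Omega$ as in Lemma \ref{boundary}, $\operatorname{vol}(\Omega)\in\mathcal V$.
\end{lem}
\begin{prf}
We may assume that $\Omega$ is not empty. By \cite{Ber} there is a nonzero polynomial $b(s)$ and a differential operator $D(s)$, with coefficients polynomial in $x$ and $s$, such that $D(s)p^{s+1}=b(s)p^s$. By \cite{Kas} we may take $b$ monic with negative rational roots. The equation is then a rational linear system in the coefficients of $D$, so we may take these to be rational.

The polynomial $p$ vanishes on $\partial\Omega$. For $\operatorname{Re}s$ large we may therefore integrate by parts without boundary terms:
$$b(s)\int_\Omega p^s=\int_\Omega p^{s+1}\cdot D(s)^T(1),$$
where $D(s)^T$ is the formal transpose. Both sides are holomorphic for $\operatorname{Re}s>0$, so they agree there. Letting $s$ decrease to $0$ gives $\operatorname{vol}(\Omega)=\int_\Omega pf$ with $f=D(0)^T(1)/b(0)\in\Q[x]$. Apply Lemma \ref{boundary}.
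\end{prf}

By a theorem of Viu-Sos \cite[Theorem 1.1]{Viu}, every nonzero real period is, up to sign, the volume of a compact semialgebraic set defined over the real algebraic numbers. By elimination of quantifiers this set is described by sign conditions on finitely many nonzero rational polynomials. Up to a negligible set it is thus a finite disjoint union of bounded sets $\Omega$ as above. Lemma \ref{volume} completes the proof of Theorem \ref{thm3}.

\section*{Concluding remarks}

Nilpotency class two is the least possible in Theorem \ref{thm1}. If $\Gamma$ is free abelian, the Fourier transform expresses $h^q_{(2)}(\wt X,M)$ as the average of $h^q(X,M\otimes\C_\chi)$ over the unitary characters $\chi$ of $\Gamma$. This function is constant outside a proper real analytic subset of a connected torus, so its average is an integer. See \cite{DL} for the corresponding limits in abelian towers. For virtually abelian groups one gets rational numbers.

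The examples do not contradict the Atiyah conjecture for $L^2$-Betti numbers, which holds for their fundamental groups. They do not decide whether an $L^2$-Betti number or an $L^2$-Hodge number of a compact K\"ahler manifold can be irrational.

The numbers computed in Theorem \ref{thm4} are periods, so by Section 6 they generate exactly the additive group of real periods. We do not know whether $h^q_{(2)}(\wt X,M)$ is a period for every nilpotent covering of a projective manifold.

\end{document}
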